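\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\la}{\mathfrak{a}}
\newcommand{\tg}{\widehat{\g}}
\newcommand{\TIG}{\widehat{G}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\per}{\mathrm{per}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\begin{document}

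\title[Invariant measures and the Hitchin--Kostant--Rallis section]
{Holomorphic differentials, invariant measures and the universality of the Hitchin--Kostant--Rallis section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a probability measure invariant under the geodesic flow of a hyperbolic surface of finite area is determined by its integrals against holomorphic cusp forms, and that finitely many weights may be discarded. No Maass forms are needed. On a closed surface it follows that every continuous function on the unit tangent bundle is, modulo constants and coboundaries, a uniform limit of sums of holomorphic differentials. These are the elements of the Hitchin bases of real Lie groups of large rank. We deduce that the Hitchin--Kostant--Rallis section is spectrally universal. For instance, the Jordan projection of any Borel Anosov representation of the surface group is approximated, uniformly on all closed curves, by a linear image of the Jordan projection of a nearly Fuchsian Hitchin representation. We also show that the first simple root spectra of Hitchin representations have dense tangent directions in the space of flows of entropy one, and yet form a nowhere dense subset of it.
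\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact Riemann surface of genus at least two, with canonical bundle $K$ and fundamental group $\Gamma$. Let $G$ be a connected non-compact simple Lie group with trivial centre and real rank $r$. The \textbf{Hitchin base} of $G$ is
$$
B(G)=\bigoplus_{i=1}^r H^0(X,K^{m_i}),
$$
where the $m_i$ are the degrees of the basic invariants of the restricted Weyl group. Extending Hitchin's construction \cite{Teich}, Garc\'ia-Prada, Pe\'on-Nieto and Ramanan \cite{GPR} built a section of the Hitchin map from the moduli space of $G$-Higgs bundles to $B(G)$. This is the \textbf{Hitchin--Kostant--Rallis section}, or HKR section. Its points correspond to the Hitchin representations of $\Gamma$ in the maximal split subgroup of $G$, which we call \textbf{HKR representations}. The origin of $B(G)$ corresponds to the Fuchsian representation $\rho_0$ that uniformizes $X$.

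Representations of $\Gamma$ also have a dynamical side. Give $X$ its hyperbolic metric, and let $UX$ be the unit tangent bundle. A non-trivial $\gamma\in\Gamma$ defines a closed orbit of the geodesic flow, of length $\ell(\gamma)$, and we call $\int_\gamma f$ the \textbf{period} of a function $f$ on $UX$. The logarithms of the eigenvalues of a Hitchin representation are the periods of H\"older functions \cite{Anosov,Sam}. So are the lengths for a negatively curved metric, and the logarithms of the multipliers of an Anosov action of $\Gamma$ on the circle.

Each side suggests a theory of infinite rank. On the side of Higgs bundles, Hitchin \cite{Diffeo} proposes one whose base consists of the holomorphic differentials of all degrees. On the dynamical side, Labourie \cite{Cross} and Tholozan \cite{Tho} embed all the Hitchin components in spaces made of reparametrizations of the geodesic flow. Labourie and Wentworth \cite{LW} raise the problem of relating the infinite rank theories, and recall a question of Labourie and Mirzakhani on the density of Hitchin representations among geodesic currents. They prove a test case: for \emph{finitely many} distinct primitive closed curves, the vectors of top eigenvalues of Hitchin representations of all ranks fill a set with non-empty interior.

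The basic issue is how much of the dynamics is seen by holomorphic differentials. A differential $q$ of degree $k$ defines a function $\wh q(v)=q(v,\dots,v)$ on $UX$. These functions lie in the discrete series part of $L^2(UX)$, so they are orthogonal to every non-constant function pulled back from $X$ that has mean zero. Accordingly, they fail to detect an infinite dimensional space of flow-invariant distributions. Our first result is that they nevertheless detect all invariant \emph{measures}. We write $\vol$ for the Liouville probability measure.

\begin{thmA}
Let $X$ be a hyperbolic surface or orbifold of finite area, and let $k_0\geq2$.
\begin{enumerate}
\item[1.] Let $\mu$ be a finite complex measure on $UX$, invariant under the geodesic flow. If $\mu(\wh q)=0$ for every holomorphic cusp form $q$ of degree at least $k_0$, then $\mu$ is a multiple of $\vol$.
\item[2.] If $X$ is compact, every continuous function on $UX$ is a uniform limit of functions
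$$
c+Zu+\sum_{k=k_0}^N\wh q_k,\qquad c\in\C,\quad u\in C^\infty(UX),\quad q_k\in H^0(X,K^k),
$$
where $Z$ is the geodesic vector field.
\end{enumerate}
\end{thmA}

Thus a geodesic current is determined by its length and its periods against the Hitchin bases. Equidistribution of invariant measures on a compact surface can be tested on holomorphic forms alone.

Our second result concerns the HKR section itself. Let $\la$ be a Cartan subspace of $G$ and $\lambda\colon G\to\la$ the Jordan projection. A function $f$ on $UX$ is \textbf{reversible} if $f(-v)=f(v)$.

\begin{thmB}
Let $X$ be compact, $f\colon UX\to\R^d$ continuous and $\varepsilon>0$. There is $r_0$ with the following property. Let $G$ have real rank at least $r_0$, and assume that its restricted root system has type $A$ or that $f$ is reversible. Then there are HKR representations $\rho$ in $G$, arbitrarily close to $\rho_0$, and linear maps $A\colon\la\to\R^d$ such that
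$$
\Big|A\lambda(\rho(\gamma))-\int_\gamma f\Big|\leq\varepsilon\,\ell(\gamma)\qquad\text{for all }\gamma\in\Gamma\setminus\{1\}.
$$
\end{thmB}

The estimate holds for all closed curves at once, and reversibility is necessary whenever the Weyl group contains $-1$. In particular, every reparametrization of the geodesic flow is a limit of flows attached to Hitchin representations. The same holds for the Jordan projection of every Borel Anosov representation of $\Gamma$ in any semisimple group.

Section \ref{sec Lie} collects the Lie theory that we need. Theorem A is proved in Section \ref{sec measures}. We integrate Poincar\'e series along a geodesic with endpoints $x,y$ on the unit circle. Taken together, all degrees produce every polynomial in $x,y$ divisible by $(x-y)^{k_0}$. A current with vanishing periods therefore gives a measure on the torus that annihilates the bidisc algebra. By the theorem of F. and M. Riesz it cannot charge a product of two null sets, and Hopf's argument then identifies it.

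The ingredients of this proof are classical. The period integrals are those of Eichler and Shimura, and of Katok \cite{Katok}, who used them to show that a cusp form is determined by its periods. The same integral transform appears in Adachi's work on holomorphic functions on the bidisc \cite{Adachi}. The fact about null sets belongs to function theory in polydiscs \cite{Rudin}. That the Liouville measure annihilates the differentials is the starting point of \cite{Affine}. To our knowledge, the converse is new.

In Section \ref{sec HKR} we prove Theorem B by combining Theorem A with a uniform version of the variation formula of \cite{LW}. We then derive consequences for Anosov representations, limit cones and lengths of simple curves. Section \ref{sec root} studies the first simple root, which gives the embedding of Hitchin components in Tholozan's space. There the tangent directions are dense, but the components are nowhere dense (Theorem \ref{thm root}). So the linear map in Theorem B cannot be replaced by that root.

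We do not obtain an effective bound for $r_0$. Nor do we determine the closure of the spectra defined by one fixed weight or root. In particular, we do not settle the question of Labourie and Mirzakhani in its original form.

\section{Maximal split subgroups and the principal basis}\label{sec Lie}

Let $G$ be as in the introduction, with Lie algebra $\g$. By Kostant and Rallis \cite{KR}, $\g$ contains a \textbf{maximal split subalgebra} $\tg$; see also \cite[Sections 2 and 3]{GPR}. It is split and simple, it has $\la$ as a Cartan subalgebra, and its roots are the indivisible restricted roots of $\g$. Let $\TIG\subset G$ be the corresponding connected subgroup. The groups $G$ and $\TIG$ have the same Weyl chambers in $\la$, so the Jordan projection of $G$ restricts to that of $\TIG$.

Let $w\in\la$ be the element on which every simple root takes the value $2$. It is the semisimple element of a principal triple $(e,w,e')$ in $\tg$. This triple integrates to a homomorphism
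$$
\varpi\colon\SL(2,\R)\to\TIG,\qquad \varpi(\mathrm{diag}(e^t,e^{-t}))=\exp(tw).
$$
By Kostant \cite{Kos}, as a module for $\SL(2,\R)$ we have
\begin{equation}\label{eq dec}
\tg=\bigoplus_{i=1}^rM_i,\qquad M_i\cong\Sym^{2m_i-2}\R^2,
\end{equation}
where $m_1=2$ and $M_1$ is spanned by the triple. Fix these isomorphisms, and let $v_1,v_2$ be the standard basis of $\R^2$.

\begin{defi}
Let $h_i\in M_i$ correspond to $\binom{2m_i-2}{m_i-1}(v_1v_2)^{m_i-1}$. The zero weight space of $w$ in $\tg$ is $\la$, so $h_1,\dots,h_r$ is a basis of $\la$. We call it the \textbf{principal basis}. The vector $h_1$ is a multiple of $w$.
\end{defi}

\begin{rk}\label{rk degrees}
In type $A_r$ the degrees $m_i$ are $2,3,\dots,r+1$. If $r\geq9$ and the type is not $A$, then $\tg$ has type $B$, $C$ or $D$, and the degrees include $2,4,\dots,2r-2$.
\end{rk}

For $\tg=\mathfrak{sl}(n,\R)$ we denote the simple roots by $\alpha_j$ and the fundamental weights by $\omega_j$.

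\begin{lm}\label{lm nonzero}
If $\tg=\mathfrak{sl}(n,\R)$, then $\omega_1(h_i)\neq0$ and $\alpha_1(h_i)\neq0$ for all $i$.
\end{lm}
\begin{proof}
Put $h=h_i$ and $k=m_i$. As $h$ has weight zero in $\Sym^{2k-2}\R^2$, we have $[e',[e,h]]=k(k-1)h$. In terms of Chevalley generators we may take $e=\sum e_j$ and $e'=\sum j(n-j)e_j'$. Then $[e',[e,h]]=\sum j(n-j)\alpha_j(h)\alpha_j^\vee$, and therefore
$$
k(k-1)\,\omega_j(h)=j(n-j)\,\alpha_j(h),\qquad 1\leq j\leq n-1.
$$
Since $\alpha_j=2\omega_j-\omega_{j-1}-\omega_{j+1}$, with $\omega_0=\omega_n=0$, this is a three term recursion for the numbers $\omega_j(h)$. If $\omega_1(h)=0$ they all vanish, which is absurd. The case $j=1$ now gives $\alpha_1(h)\neq0$.
\end{proof}

\section{Holomorphic differentials and invariant measures}\label{sec measures}

\subsection{Basic theory}
In this section $X=\Gamma\backslash\D$, where $\D$ is the unit disc with its metric of curvature $-1$ and $\Gamma$ is a lattice in its group of holomorphic automorphisms. The group $\Gamma$ acts freely on $U\D$, and $UX=\Gamma\backslash U\D$. We write $\phi_t$ for the geodesic flow.

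A tangent vector at $z\in\D$ is a complex number $v$, and it has length one when $|v|=(1-|z|^2)/2$. For $q=p(z)\,dz^k$ we have $\wh q(z,v)=p(z)v^k$. Let $Q_k$ be the space of $\Gamma$-invariant holomorphic differentials $q$ of degree $k$ for which $\wh q$ is bounded. These are the \textbf{cusp forms} of degree $k$, or of weight $2k$. If $X$ is a compact surface, then $Q_k=H^0(X,K^k)$. The measure $\vol$ is invariant under rotation of the fibres, so $\vol(\wh q)=0$ for $q\in Q_k$, $k\geq1$.

An oriented geodesic of $\D$ is determined by its forward endpoint $x$ and its backward endpoint $y$ on the unit circle $\T$. Hence $U\D\cong\mc G\times\R$, where $\mc G$ is the complement of the diagonal in $\T^2$ and the flow is translation in $\R$. A finite complex invariant measure $\mu$ on $UX$ lifts to a measure $\nu\otimes dt$ on $U\D$. Here $\nu$ is a locally finite complex measure on $\mc G$, the \textbf{current} of $\mu$. The total variation $|\mu|$ is invariant, and its current is $|\nu|$.

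\begin{lm}\label{lm bounded}
For $k\geq2$, the function $\sum_{\gamma\in\Gamma}(1-|\gamma z|^2)^k$ is bounded on $\D$, and the series converges locally uniformly.
\end{lm}
\begin{proof}
We have $1-|\gamma z|^2\leq4e^{-d(z,\gamma^{-1}0)}$. The orbit of $0$ is uniformly separated and its stabilizer is finite. Comparing areas, there is $C$ such that, for every $z$ and $R$, at most $Ce^R$ elements $\gamma$ satisfy $d(z,\gamma^{-1}0)\leq R$. Both claims follow, since $k>1$.
\end{proof}

\subsection{Integration along geodesics}

\begin{lm}\label{lm integral}
Let $c(t)$ be a unit speed geodesic from $y$ to $x$, let $p$ be a polynomial, and let $k\geq1$. Then
$$
\int_\R p(c(t))\,c'(t)^k\,dt=(x-y)^k\int_0^1p\big(sx+(1-s)y\big)\,s^{k-1}(1-s)^{k-1}\,ds.
$$
\end{lm}
\begin{proof}
Unit speed translation along the geodesic is generated by the holomorphic vector field that vanishes at $x$ and $y$ and has derivative $1$ at $y$. Thus $c'=(x-c)(c-y)/(x-y)$, and the left hand side equals
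$$
\int_y^xp(z)\left(\frac{(x-z)(z-y)}{x-y}\right)^{k-1}dz.
$$
The integrand is a polynomial, so we may integrate along the chord $z=sx+(1-s)y$.
\end{proof}

For $p(z)=z^j$, denote the right hand side by $P_{k,j}(x,y)$.

\begin{lm}\label{lm span}
The polynomials $P_{k,j}$ with $k\geq k_0$ and $j\geq0$ span the ideal $(x-y)^{k_0}\,\C[x,y]$.
\end{lm}
\begin{proof}
The polynomial $P_{k,j}$ is homogeneous of degree $k+j$ and divisible by $(x-y)^k$. On the diagonal the quotient equals $b_kx^j$, where
$$
b_k=\int_0^1s^{k-1}(1-s)^{k-1}ds>0.
$$
So $P_{k,j}$ vanishes to order exactly $k$ along the diagonal. For fixed $N\geq k_0$, the polynomials $P_{k,N-k}$ with $k_0\leq k\leq N$ are therefore linearly independent. There are $N-k_0+1$ of them, and this is the dimension of the degree $N$ part of the ideal.
\end{proof}

\begin{prop}\label{prop moments}
Let $\mu$ be a finite complex invariant measure on $UX$ with current $\nu$, and let $k_0\geq2$. Then $\sigma=(x-y)^{k_0}\nu$, extended by zero to the diagonal, is a finite measure on $\T^2$. If $\mu(\wh q)=0$ for all $q\in Q_k$ with $k\geq k_0$, then
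\begin{equation}\label{eq moments}
\int_{\T^2}x^ay^b\,d\sigma=0\qquad\text{for all }a,b\geq0.
\end{equation}
\end{prop}
\begin{proof}
Let $k\geq2$. By Lemma \ref{lm bounded}, the sum of the $\Gamma$-translates of the function $|v|^k$ on $U\D$ is bounded. Since $|\mu|$ is finite, unfolding gives
\begin{equation}\label{eq finite}
\int_{\mc G}\int_\R|c'(t)|^k\,dt\,d|\nu|<\infty.
\end{equation}
By Lemma \ref{lm integral} with $p=1$, the inner integral is at least $b_k|x-y|^k$. Hence $\sigma$ is finite.

By Lemma \ref{lm bounded} again, the Poincar\'e series $q=\sum_\gamma\gamma^*(z^jdz^k)$ belongs to $Q_k$. In view of (\ref{eq finite}) we may unfold and apply Fubini's theorem, which gives
$$
\mu(\wh q)=\int_{\mc G}\int_\R c(t)^jc'(t)^k\,dt\,d\nu=\int_{\mc G}P_{k,j}\,d\nu.
$$
If these integrals vanish for all $k\geq k_0$ and $j\geq0$, then Lemma \ref{lm span} yields (\ref{eq moments}).
\end{proof}

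\subsection{The uniqueness theorem}
We use the theorem of F. and M. Riesz in the following form: a finite complex measure on $\T$ that annihilates $x^a$ for all $a\geq0$ is absolutely continuous with respect to Lebesgue measure.

\begin{lm}\label{lm riesz}
Let $\sigma$ be a finite complex measure on $\T^2$ satisfying (\ref{eq moments}). If $E,F\subset\T$ are Borel sets of Lebesgue measure zero, then $|\sigma|(E\times F)=0$.
\end{lm}
\begin{proof}
Fix $b\geq0$. The projection of $y^b\sigma$ to the first factor annihilates every $x^a$ with $a\geq0$, so it is absolutely continuous. Hence, for each Borel set $E'\subset E$,
$$
\int_{E'\times\T}y^b\,d\sigma=0.
$$
This holds for all $b\geq0$. A second application of the theorem shows that the measure $F'\mapsto\sigma(E'\times F')$ is absolutely continuous. Thus $\sigma$ vanishes on every Borel rectangle in $E\times F$, and therefore on every Borel subset of $E\times F$.
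\end{proof}

\begin{thm}\label{thm unique}
Let $k_0\geq2$, and let $\mu$ be a finite complex invariant measure on $UX$ such that $\mu(\wh q)=0$ for all $q\in Q_k$ with $k\geq k_0$. Then $\mu=\mu(UX)\,\vol$.
\end{thm}
\begin{proof}
Let $f$ be a continuous function on $UX$ with compact support. Put
$$
f^\pm(v)=\lim_{T\to\infty}\frac1T\int_0^Tf(\phi_{\pm t}v)\,dt
$$
wherever the limit exists, and regard these functions also on $U\D$.

Two orbits with the same forward endpoint converge to each other after a shift of time, and $f$ is uniformly continuous. Hence the condition that $f^+(v)$ exists and equals $\vol(f)$ depends only on the forward endpoint of $v$. Let $E\subset\T$ be the Borel set of endpoints for which it fails. The flow is ergodic for $\vol$, and the current of $\vol$ is in the Lebesgue class. By Birkhoff's theorem and Fubini's theorem, $E$ has Lebesgue measure zero. Using $f^-$ and backward endpoints, we obtain in the same way a null set $F$.

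Proposition \ref{prop moments} and Lemma \ref{lm riesz} give $|\sigma|(E\times F)=0$. Since $x-y$ does not vanish on $\mc G$, the set $(E\times F)\cap\mc G$ is null for $|\nu|$. So for $|\mu|$-almost every $v$, at least one of $f^+(v)$ and $f^-(v)$ equals $\vol(f)$.

Now apply Birkhoff's theorem to the finite invariant measure $|\mu|$. It shows that $f^+$ and $f^-$ exist and agree $|\mu|$-almost everywhere. Thus $f^+=\vol(f)$ almost everywhere for $|\mu|$. By the invariance of $\mu$ and dominated convergence,
$$
\mu(f)=\mu(f^+)=\mu(UX)\,\vol(f).
$$
As $f$ was arbitrary, the theorem follows.
\end{proof}

\begin{cor}\label{cor weyl}
Fix $k_0\geq2$.
\begin{enumerate}
\item[1.] Two invariant probability measures that agree on $Q_k$ for all $k\geq k_0$ are equal.
\item[2.] Let $\mu_j$ be invariant probability measures such that $\mu_j(\wh q)\to0$ for each $q\in Q_k$, $k\geq k_0$. Then every vague limit point of $(\mu_j)$ is a multiple of $\vol$. If $X$ is compact, or if the sequence is tight, then $\mu_j\to\vol$.
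\end{enumerate}
\end{cor}
\begin{proof}
For 1., apply Theorem \ref{thm unique} to the difference, which has total mass zero. For 2., note that $\wh q$ tends to zero in the cusps. Hence any vague limit point is an invariant measure that annihilates these functions.
\end{proof}

For example, to prove quantum unique ergodicity on a compact hyperbolic surface it suffices to test the microlocal lifts against holomorphic differentials of large degree.

\subsection{Uniform approximation}
From now on $X$ is a compact surface.

\begin{thm}\label{thm approx}
Let $f\colon UX\to\C$ be continuous, $k_0\geq2$ and $\varepsilon>0$. There are $u\in C^\infty(UX)$ and finitely many $q_k\in H^0(X,K^k)$, with $k\geq k_0$, such that
\begin{equation}\label{eq approx}
\Big\|f-\vol(f)-Zu-\sum_k\wh q_k\Big\|_\infty<\varepsilon.
\end{equation}
If $f$ is reversible, one can use even degrees only.
\end{thm}
\begin{proof}
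Let $V\subset C(UX)$ be spanned by the functions $Zu$ and $\wh q_k$ with $k\geq k_0$. A complex measure that annihilates all the $Zu$ is invariant. By Theorem \ref{thm unique}, every measure that annihilates $V$ is a multiple of $\vol$, and so it annihilates $f-\vol(f)$. The Hahn--Banach theorem gives (\ref{eq approx}).

Let $\tau(v)=-v$. Then $\wh q_k\circ\tau=(-1)^k\wh q_k$ and $(Zu)\circ\tau=-Z(u\circ\tau)$. If $f\circ\tau=f$, averaging the expression in (\ref{eq approx}) over $\tau$ removes the odd degrees.
\end{proof}

This completes the proof of Theorem A. For real $f$, take real parts in (\ref{eq approx}) and integrate over closed orbits. We get
\begin{equation}\label{eq periods}
\Big|\int_\gamma f-\vol(f)\,\ell(\gamma)-\sum_k\Re\int_\gamma\wh q_k\Big|\leq\varepsilon\,\ell(\gamma)\qquad\text{for all }\gamma\neq1.
\end{equation}

\begin{rk}
Theorem \ref{thm approx} is false in every H\"older norm. Let $g$ be a real non-constant eigenfunction of the Laplacian, pulled back to $UX$, and consider
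$$
D(f)=\int_\R\vol\big((f\circ\phi_t)\,g\big)\,dt.
$$
By exponential mixing, $D$ is continuous on H\"older functions. It kills constants and coboundaries. It also kills every $\wh q$, since $\wh q$ and $g$ generate orthogonal subrepresentations of $L^2(UX)$. But the variance $D(g)$ is positive, because $g$ is not a coboundary \cite{GK}. Thus $D$ is a non-zero invariant distribution of total mass zero that holomorphic differentials do not detect.
\end{rk}

\section{The Hitchin--Kostant--Rallis section near its base point}\label{sec HKR}

\subsection{HKR representations}
Choose a lift $j\colon\Gamma\to\SL(2,\R)$ of the uniformizing representation. This amounts to the choice of a square root of $K$. Put $\rho_0=\varpi\circ j$, so that
$$
\lambda(\rho_0(\gamma))=\tfrac12\ell(\gamma)\,w.
$$
Let $\mc H(G)$ be the connected component of $\rho_0$ in $\Hom(\Gamma,\TIG)$. By the main theorem of \cite{GPR} and by \cite{Teich}, its elements are, up to conjugation, the monodromies of the points of the HKR section. For $G=\PSL(n,\R)$ they are the Hitchin representations.

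\subsection{The first variation}
The derivative in the next proposition is the Gardiner formula of Labourie and Wentworth \cite{LW}. We include a proof to fix the normalization, and because we need a remainder that is uniform in $\gamma$.

\begin{prop}\label{prop variation}
For every $(q_1,\dots,q_r)\in B(G)$ there are a real analytic path $\rho_t$ in $\mc H(G)$ through $\rho_0$, and constants $C,\delta>0$, such that
\begin{equation}\label{eq variation}
\Big|\lambda(\rho_t(\gamma))-\tfrac12\ell(\gamma)\,w-t\sum_{i=1}^r\Big(\Re\int_\gamma\wh q_i\Big)h_i\Big|\leq Ct^2\,\ell(\gamma)
\end{equation}
for all $|t|\leq\delta$ and all $\gamma\neq1$.
\end{prop}
\begin{proof}
We first construct the path. Work in the upper half plane, and write $q_i=p_i(z)\,dz^{m_i}$. Using (\ref{eq dec}), define a $\tg$-valued form
$$
\eta=\sum_i\Re\big(p_i(z)\,(zv_1+v_2)^{2m_i-2}\,dz\big).
$$
It is closed and equivariant for $\mathrm{Ad}\,\rho_0$. Hence $u(\gamma)=\int_{z_0}^{\gamma z_0}\eta$ is a cocycle. By (\ref{eq dec}) and the Zariski density of $j(\Gamma)$ we have $H^0(\Gamma,\tg)=0$, and by duality $H^2(\Gamma,\tg)=0$. So near $\rho_0$ the space $\Hom(\Gamma,\TIG)$ is a real analytic manifold, whose tangent space is the space of cocycles \cite{Goldman}. Choose an analytic path with
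$$
\rho_t(\gamma)=\exp\big(tu(\gamma)+O(t^2)\big)\rho_0(\gamma).
$$

Next we compute the derivative. Choose dominant weights $\chi_1,\dots,\chi_r$ in the root lattice of $\tg$ that form a basis of $\la^*$. For $\chi$ among them, let $V_\chi$ be the irreducible module of highest weight $\chi$. The logarithm of the spectral radius of $g\in\TIG$ on $V_\chi$ is $\chi(\lambda(g))$.

Fix $\gamma\neq1$. After conjugating by an element of $\SL(2,\R)$, we may assume that $j(\gamma)=\pm\mathrm{diag}(e^{\ell/2},e^{-\ell/2})$, where $\ell=\ell(\gamma)$. The top eigenvalue of $\rho_0(\gamma)$ on $V_\chi$ is simple, with the highest weight line as eigenspace. First order perturbation theory gives
$$
\frac{d}{dt}\Big|_{t=0}\chi\big(\lambda(\rho_t(\gamma))\big)=\chi\big(u(\gamma)_0\big),
$$
where $u(\gamma)_0\in\la$ is the component of weight zero. This component does not change if we add a coboundary to $u$, so we may take $z_0$ on the axis $z=\sqrt{-1}\,e^s$ of $\gamma$. The component of weight zero of $(zv_1+v_2)^{2m_i-2}$ is $z^{m_i-1}h_i$. Along the axis we have $dz=z\,ds$ and $\wh q_i=p_i(z)z^{m_i}$. Therefore
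$$
u(\gamma)_0=\sum_i\Big(\Re\int_\gamma\wh q_i\Big)h_i.
$$

It remains to bound the remainder. The path extends holomorphically to small complex $t$, with values in the representations of $\Gamma$ in the complex adjoint group of $\tg$. The representation $\rho_0$ is Anosov with respect to the Borel subgroup, and this is an open condition \cite{Anosov,GW}. Hence there is $\delta>0$ such that $\rho_t(\gamma)$ has a simple eigenvalue of strictly largest modulus on each $V_\chi$, for all complex $|t|\leq2\delta$ and all $\gamma\neq1$. This eigenvalue is holomorphic in $t$, so the logarithm $L_\gamma(t)$ of its modulus is harmonic.

We have $L_\gamma\geq0$, since the determinant is one. The images of a finite generating set are bounded on the disc $|t|\leq2\delta$, and $\gamma$ has a conjugate of word length at most a constant times $\ell(\gamma)$. Thus $L_\gamma\leq C_1\ell(\gamma)$ on this disc, with $C_1$ independent of $\gamma$. The interior estimates for harmonic functions bound the second derivatives of $L_\gamma$ on $|t|\leq\delta$ by $C_2\ell(\gamma)$. Taylor's formula gives (\ref{eq variation}).
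\end{proof}

\subsection{Universality}
We can now prove the second theorem of the introduction.

\begin{proof}[Proof of Theorem B]
Write $f=(f_1,\dots,f_d)$. We apply (\ref{eq periods}) to $f_1,\dots,f_d$ in turn, with error $\varepsilon/2d$, each time choosing $k_0$ larger than $2$ and larger than all the degrees already used. This produces pairwise disjoint finite sets $I_1,\dots,I_d$ of integers $k\geq3$, and a differential $q_{(k)}$ of degree $k$ for each $k\in I=\bigcup I_a$, such that
\begin{equation}\label{eq blocks}
\Big|\int_\gamma f_a-\vol(f_a)\,\ell(\gamma)-\sum_{k\in I_a}\Re\int_\gamma\wh q_{(k)}\Big|\leq\frac{\varepsilon}{2d}\,\ell(\gamma).
\end{equation}
If $f$ is reversible, we choose all these degrees even.

Let $r_0=\max(I\cup\{9\})$, and let $G$ be as in the statement. By Remark \ref{rk degrees}, each $k\in I$ equals $m_{i(k)}$ for some index $i(k)\neq1$. Apply Proposition \ref{prop variation} to the point of $B(G)$ whose entry of index $i(k)$ is $q_{(k)}$, the other entries being zero. For $0<t\leq\min(\delta,1)$, define linear forms $A_1,\dots,A_d$ on the basis $w,h_2,\dots,h_r$ of $\la$ by
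$$
A_a(w)=2\,\vol(f_a),\qquad A_a(h_{i(k)})=\frac1t\quad\text{for }k\in I_a,
$$
and by zero on the remaining basis vectors. Their norms are $O(1/t)$. By (\ref{eq variation}),
$$
\Big|A_a\lambda(\rho_t(\gamma))-\vol(f_a)\,\ell(\gamma)-\sum_{k\in I_a}\Re\int_\gamma\wh q_{(k)}\Big|\leq C't\,\ell(\gamma),
$$
where $C'$ is independent of $t$ and $\gamma$. Combining this with (\ref{eq blocks}), we see that $\rho=\rho_t$ and $A=(A_1,\dots,A_d)$ satisfy the required inequality for all sufficiently small $t>0$.
\end{proof}

\begin{rk}
Suppose that the Weyl group contains $-1$. Then $\lambda(g^{-1})=\lambda(g)$ for all $g\in G$. So a function that can be approximated to every accuracy using such groups has the same periods as its reversible part. In this sense the hypothesis of Theorem B is sharp.
\end{rk}

\subsection{Some consequences}

\begin{cor}\label{cor universal}
Let $\varepsilon>0$. In each of the following cases, for all large $n$, there is a Hitchin representation $\rho$ in $\PSL(n,\R)$, arbitrarily close to $\rho_0$, with the stated property.
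\begin{enumerate}
\item[1.] Given a positive continuous function $f$ on $UX$, there is a linear form $\psi$ on $\la$ such that, for all $\gamma\neq1$,
$$
1-\varepsilon\leq\frac{\psi(\lambda(\rho(\gamma)))}{\int_\gamma f}\leq1+\varepsilon.
$$
\item[2.] Given a representation $\rho'$ of $\Gamma$ in a real semisimple linear group, Anosov with respect to a minimal parabolic subgroup, there is a linear map $A$ such that, for all $\gamma\neq1$,
$$
|A\lambda(\rho(\gamma))-\lambda(\rho'(\gamma))|\leq\varepsilon\,\ell(\gamma).
$$
\item[3.] Given a non-empty compact convex set $P\subset\R^d$, there is a linear map $A$ such that the set of vectors $A\lambda(\rho(\gamma))/\ell(\gamma)$ is within Hausdorff distance $\varepsilon$ of $P$.
\end{enumerate}
Statement 3. holds for HKR representations in every $G$ of large real rank.
\end{cor}
\begin{proof}
For 1., apply Theorem B with error $\varepsilon\min f$. For 2., recall that $\lambda(\rho'(\gamma))$ is the period of a H\"older function with values in the Cartan subspace of the target group \cite{Sam,BCLS}.

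For 3., choose an $\varepsilon/2$-dense set $p_1,\dots,p_N$ in $P$, and primitive closed geodesics $\gamma_1,\dots,\gamma_N$ that are distinct as unoriented curves. A partition of unity gives a continuous reversible function $f\colon UX\to P$ that equals $p_i$ on the orbits of $\gamma_i^{\pm1}$. Its averages over closed orbits lie in $P$ and include all the $p_i$. Now apply Theorem B with error $\varepsilon/2$.
\end{proof}

Applying 3. to $P\times\{1\}$ shows that every pointed closed convex cone is a limit of linear images of limit cones of HKR representations.

For a Hitchin representation $\rho$ in $\PSL(n,\R)$, let $L_\gamma(\rho)=\omega_1(\lambda(\rho(\gamma)))$ be the logarithm of the top eigenvalue. These numbers are the periods of a H\"older function \cite{Sam}. We denote by $L_\mu(\rho)$ its integral against an invariant probability measure $\mu$.

\begin{cor}\label{cor shorten}
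\begin{enumerate}
\item[1.] If $\rho_0$ is a critical point of $L_\mu$ for infinitely many $n$, then $\mu=\vol$.
\item[2.] Let $O\subset UX$ be open and non-empty. For all large $n$ there are Hitchin representations $\rho$, arbitrarily close to $\rho_0$, and constants $c<1$, such that $L_\gamma(\rho)\leq c\,L_\gamma(\rho_0)$ for every closed orbit $\gamma$ that avoids $O$.
\end{enumerate}
\end{cor}
\begin{proof}
Closed orbit measures are dense among invariant probability measures \cite{Sigmund}, so (\ref{eq variation}) extends to $\mu$. The derivative of $L_\mu$ along the path defined by a single differential $q$ of degree $m_i$ is therefore $\omega_1(h_i)\Re\mu(\wh q)$. By Lemma \ref{lm nonzero}, applied to the paths of $q$ and $\sqrt{-1}\,q$, a critical point forces $\mu(\wh q)=0$ in all degrees $2,\dots,n$. Now 1. follows from Theorem \ref{thm unique}.

For 2., choose a continuous real function $f$ with $\vol(f)=0$ and $f\leq-2$ outside $O$. By (\ref{eq periods}) there are differentials $q_k$ such that $\sum_k\Re\int_\gamma\wh q_k\leq-\ell(\gamma)$ whenever $\gamma$ avoids $O$. Let $n$ exceed their degrees. Divide each $q_k$ by the corresponding non-zero number $\omega_1(h_i)$, and apply Proposition \ref{prop variation}. For small $t>0$ and all such $\gamma$ we obtain
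$$
L_\gamma(\rho_t)\leq L_\gamma(\rho_0)-\tfrac t2\,\ell(\gamma).
$$
Since $L_\gamma(\rho_0)=(n-1)\ell(\gamma)/2$, the result follows.
\end{proof}

\begin{rk}
For each $N$, the geodesics with at most $N$ self-intersections avoid a non-empty open subset of $X$, by Birman and Series \cite{BS}. So all of them can be shortened at once, by a definite factor, with a small Hitchin deformation. In Teichm\"uller space this is impossible already for simple curves, by a theorem of Thurston \cite{Thurston}.
\end{rk}

\section{The spectrum of the first simple root}\label{sec root}

We use the standard facts on pressure and equilibrium states of H\"older functions \cite{BR,PP}. Let $\mc P$ be the set of positive H\"older functions $f$ on $UX$ whose pressure satisfies $P(-f)=0$, two functions being identified when they have the same periods. These are the reparametrizations of the geodesic flow of entropy one, which form one model of the space studied in \cite{Tho}. We give $\mc P$ the distance defined by
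$$
\|f\|_\per=\sup_{\gamma\neq1}\frac{1}{\ell(\gamma)}\Big|\int_\gamma f\Big|.
$$
By \cite{Sigmund} and the variational principle, the pressure is $1$-Lipschitz for this seminorm. The tangent space to $\mc P$ at the constant function $1$ consists of the H\"older functions $f$ with $\vol(f)=0$.

A Hitchin representation $\rho$ in $\PSL(n,\R)$ defines a function $f_\rho$ with periods $\alpha_1(\lambda(\rho(\gamma)))$. By Potrie and Sambarino \cite{PS}, $f_\rho$ lies in $\mc P$. Note that $f_{\rho_0}=1$ for every $n$.

We regard a $1$-form on $X$ as a function on $UX$, and write $\mu_f$ for the equilibrium state of $-f$.

\begin{defi}
An element $f\in\mc P$ is \textbf{balanced} if $\mu_f(\beta)=0$ for every closed $1$-form $\beta$ on $X$.
\end{defi}

\begin{thm}\label{thm root}
\begin{enumerate}
\item[1.] The vectors $\frac{d}{dt}\big|_{t=0}f_{\rho_t}$, where $\rho_t$ is a path of Hitchin representations of any rank through $\rho_0$, are dense for $\|\cdot\|_\per$ in the tangent space to $\mc P$ at $1$.
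\item[2.] For every Hitchin representation $\rho$, the function $f_\rho$ is balanced.
\item[3.] The balanced elements form a closed nowhere dense subset of $\mc P$.
\end{enumerate}
\end{thm}
\begin{proof}
For 1., let $\vol(f)=0$ and choose differentials $q_k$ as in (\ref{eq periods}). Let $n$ exceed their degrees, and divide each $q_k$ by the corresponding number $\alpha_1(h_i)$, which is non-zero by Lemma \ref{lm nonzero}. For the path given by Proposition \ref{prop variation}, the derivative of $f_{\rho_t}$ has periods $\sum_k\Re\int_\gamma\wh q_k$. It is thus within $\varepsilon$ of $f$.

Statement 2. is a consequence of the work of Bridgeman, Canary, Labourie and Sambarino. By \cite[Theorem 1.3]{Roots}, the current of $\mu_{f_\rho}$ is proportional to the Liouville current $\nu_\rho$ of $\rho$. If $\xi$ and $\xi^*$ are the limit curves of $\rho$ in projective space and in its dual, then for disjoint arcs
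$$
\nu_\rho([x,x']\times[y,y'])=\frac12\left|\,\log\frac{\langle\xi(x),\xi^*(y)\rangle\,\langle\xi(x'),\xi^*(y')\rangle}{\langle\xi(x),\xi^*(y')\rangle\,\langle\xi(x'),\xi^*(y)\rangle}\right|.
$$
Let $\gamma$ represent a simple closed geodesic, and let $I$ and $J$ be the two arcs bounded by its fixed points. For $x\in I$, the set $[x,\gamma x)\times J$ is a fundamental domain for the action of $\gamma$ on $I\times J$. The values of $\xi^*$ at the endpoints of $J$ are the eigenlines of the transpose of $\rho(\gamma)$ for its largest and smallest eigenvalues. So the mass of the fundamental domain is half the logarithm of the ratio of these eigenvalues. The same value is obtained after exchanging $I$ and $J$.

Hence the closed geodesic is crossed with equal mass in the two directions. In other words, $\mu_{f_\rho}(\beta)=0$ when $\beta$ is Poincar\'e dual to it. These classes span $H^1(X,\R)$, and exact forms are coboundaries. This proves 2.

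For 3., we first observe that $f$ is balanced if and only if
\begin{equation}\label{eq pressure}
P(-f+\beta)\geq0\qquad\text{for every closed $1$-form }\beta.
\end{equation}
If $f$ is balanced, (\ref{eq pressure}) follows by inserting $\mu_f$ in the variational principle. Conversely, (\ref{eq pressure}) says that $s\mapsto P(-f+s\beta)$ has a minimum at $0$, where its derivative is $\mu_f(\beta)$. Condition (\ref{eq pressure}) is closed for $\|\cdot\|_\per$.

Now let $f$ be balanced, and let $\beta$ be a closed form that is not exact. For small $s$ there is a unique $c_s>0$ such that $f_s=c_s(f+s\beta)$ lies in $\mc P$, and $f_s\to f$ as $s\to0$. Suppose that $f_s$ is balanced for some $s\neq0$. Put $\mu=\mu_f$ and $\mu'=\mu_{f_s}$, and let $\mathrm{h}$ denote entropy. The variational principle gives
$$
\mu(f)=\mathrm{h}(\mu)\leq\mu(f_s)=c_s\,\mu(f),\qquad c_s\,\mu'(f)=\mathrm{h}(\mu')\leq\mu'(f).
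$$
So $c_s=1$, and $\mu$ is an equilibrium state for both $-f$ and $-f_s$. These functions have the same pressure, so they have the same periods. Then $\beta$ is exact, a contradiction. Thus the set of balanced elements has empty interior.
\end{proof}

\begin{rk}
The union of the Hitchin components is therefore not dense in $\mc P$, although by 1. no continuous linear condition on tangent vectors at a Fuchsian point detects this. The linearization of the balancing condition is a covariance with $\beta$, and it is not continuous for $\|\cdot\|_\per$. We do not know whether every balanced element of $\mc P$ is a limit of the functions $f_\rho$.
\end{rk}

\end{document}
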